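\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\lMA}{\lambda_{MA}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A Two-Term Weyl Law for the Monge-Amp\`ere Problem]{A Two-Term Weyl Law for the Linearized Monge-Amp\`ere Eigenvalue Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum of the operator obtained by linearizing the Monge-Amp\`ere eigenvalue problem at its eigenfunction. For every bounded convex domain $\Om\subset\R^n$, $n\ge 2$, we prove that the number of eigenvalues not exceeding $\mu$ is
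$$a_n\,\lMA^{\frac12}\,|\Om|\,\mu^{\frac n2}-b_n\,\lMA^{\frac{n-1}{2(n+1)}}\as(\Om)\,\mu^{\frac n2-\frac1{n+1}}+o\big(\mu^{\frac n2-\frac1{n+1}}\big).$$
Here $\lMA$ is the Monge-Amp\`ere eigenvalue, $\as(\Om)$ is Blaschke's affine surface area, and $a_n,b_n$ are positive dimensional constants. The formula needs no boundary regularity, no averaging in $\mu$, and no hypothesis on periodic trajectories. The remainder after the first term is bounded uniformly over all convex domains. It follows that the spectrum determines the affine isoperimetric ratio of $\Om$, and that it distinguishes ellipsoids from all other convex domains.
\end{abstract}

\maketitle

\section{Introduction and Main Result}\label{sec:intro}

Throughout, $\Om$ denotes a bounded open convex subset of $\R^n$, $n\ge2$, with no further assumption on its boundary. We are concerned with non-zero convex solutions of
\begin{equation}\label{EP}
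\begin{cases}
\det D^2u=\lambda(-u)^n&\quad\text{in }\Om,\\
u=0&\quad\text{on }\partial\Om.
\end{cases}
\end{equation}
Lions \cite{Lions} and Tso \cite{Tso} treated smooth, uniformly convex domains, and Le \cite{Le18} removed these assumptions.

\begin{Theorem}[Lions '85, Tso '90, Le '18]\label{existence}
There is exactly one $\lambda=\lMA>0$ for which \eqref{EP} has a non-zero convex solution $u\in C(\overline\Om)\cap C^\infty(\Om)$. This solution is unique up to a positive factor, and it minimizes the quotient $R(u)=\int_\Om|u|\det D^2u\big/\int_\Om|u|^{n+1}$.
\end{Theorem}

The dependence of $\lMA$ on the domain was studied in \cite{BNT,Le18}.

\begin{Theorem}[Brandolini-Nitsch-Trombetti '09, Le '18]\label{BNT}
The number $\lMA|\Om|^2$ is an affine invariant of $\Om$. It lies between two positive dimensional constants, and it is largest for ellipsoids.
\end{Theorem}

Simplices are conjectured to give the smallest value \cite{Le18}; Gu \cite{Gu} recently proved this in the plane.

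Abedin and Kitagawa \cite{AK} showed that the eigenfunction is the limit of the inverse iteration
\begin{equation}\label{iteration}
\det D^2u_{k+1}=R(u_k)(-u_k)^n\quad\text{in }\Om,\qquad u_{k+1}=0\quad\text{on }\partial\Om,
\end{equation}
and Le \cite{Le20} extended their theorem to general initial data. To see which linear problem lies behind \eqref{EP} and \eqref{iteration}, put $w=-u$, let $(u^{ij})$ be the inverse of $D^2u$, and define
$$L\vp:=-w\,u^{ij}\vp_{ij}.$$
Then $Lw=nw$, and formal differentiation of the map $u_k\mapsto u_{k+1}$ at $u$ gives $nL^{-1}$. Thus the eigenvalues of $L$ play the role of the higher eigenvalues of \eqref{EP}, and they give the factors by which the linearized iteration damps the components of the error.

The cofactor matrix $\Phi=\lMA w^n(u^{ij})$ of $D^2u$ is divergence free. Hence $L$ is symmetric and non-negative on $C_c^\infty(\Om)\subset L^2(\Om,w^{n-1}dx)$. We use the same letter for its Friedrichs extension, which imposes the Dirichlet condition, and we write $N(\mu)$ for the number of its eigenvalues in $[0,\mu]$, counted with multiplicity. The spectrum of $L$ does not change when $u$ is multiplied by a constant or $\Om$ is replaced by an affine image.

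As pointed out in \cite{AK}, the difficulty in working with $\Phi$ is that it degenerates at $\partial\Om$. For smooth, uniformly convex domains the degeneracy is described in \cite{Savin,LeSavin}. On a general convex domain $u$ is Lipschitz \cite{Le25}, but the Hessian behaves quite differently at curved points, flat pieces and corners. We show that the high-energy spectrum nevertheless obeys a single law. Its second term involves the \emph{affine surface area}
$$\as(\Om):=\int_{\partial\Om}\kappa^{\frac1{n+1}}\,d\mathcal H^{n-1},$$
where $\kappa$ is the Gauss curvature, defined almost everywhere by Aleksandrov's theorem. Let $\omega_n$ be the volume of the unit ball, and set
$$a_n:=\frac{\omega_n}{(2\pi)^n},\qquad \alpha:=\frac1{n+1},\qquad \gamma:=\frac n2-\frac1{n+1}.$$

\begin{Theorem}\label{Main}
There are constants $b_n,C_n>0$, depending only on $n$, such that the following hold for every bounded convex domain $\Om\subset\R^n$.
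\begin{itemize}
\item[(i)] The spectrum of $L$ is discrete, and for all $\mu\ge1$,
$$\Big|N(\mu)-a_n\lMA^{\frac12}|\Om|\,\mu^{\frac n2}\Big|\le C_n\,\mu^{\gamma}.$$
\item[(ii)] As $\mu\to\infty$,
$$N(\mu)=a_n\lMA^{\frac12}|\Om|\,\mu^{\frac n2}-b_n\lMA^{\frac{n-1}{2(n+1)}}\as(\Om)\,\mu^{\gamma}+o(\mu^\gamma).$$
\end{itemize}
\end{Theorem}

The constant $b_n$ is given in \eqref{bn} in terms of an explicit operator on a half-space. Part (ii) shows that the exponent in (i) is optimal. It also answers an affine version of Kac's question about hearing the shape of a drum.

\begin{Corollary}\label{hearing}
The spectrum of $L$ determines both $\lMA|\Om|^2$ and the affine isoperimetric ratio $\as(\Om)^{n+1}/|\Om|^{n-1}$. A bounded convex domain with the same spectrum as a ball is an ellipsoid.
\end{Corollary}

The proof of Theorem \ref{Main} is organized around one function, $P=u^{ij}w_iw_j/w$, which has three roles. It is a Hardy weight for $L$ (Lemma \ref{hardy}). It is an explicit multiple of the Gauss curvature of the level sets of $w$, which gives a sharp bound on its distribution function (Lemma \ref{levelsets}). Finally, $(1+P)^{-1/2}$ is the scale below which $L$ is uniformly elliptic with smooth coefficients (Lemma \ref{charts}). Together these facts prove (i) and confine the second term to the layer where $P\approx\mu$ and $w\approx\mu^{-\alpha}$. We parametrize this layer by the Gauss maps of the level sets, so that dominated convergence on $\Sp$ becomes available. Directions in which the curvature function of $\Om$ vanishes contribute nothing. In almost every other direction, Savin's pointwise boundary estimate \cite{Savin} shows that $L$ blows up to the half-space operator (Lemmas \ref{expansion} and \ref{blowup}).

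Let us compare Theorem \ref{Main} with earlier work. The interior theory of the linearized Monge-Amp\`ere operator is due to Caffarelli and Guti\'errez \cite{CG}, and Maldonado and Stinga \cite{MS} used its Dirichlet eigenfunctions on sections to define fractional powers. We know of no previous eigenvalue asymptotics for $L$.

For the Dirichlet Laplacian, Ivrii's two-term formula for the counting function \cite{Ivrii} assumes that periodic billiard trajectories have measure zero. The two-term formulas of Frank and Larson \cite{FL} for Lipschitz and convex domains concern Riesz means. Neither a dynamical hypothesis nor averaging is needed here, because $\gamma>\frac{n-1}2$.

When $\Om$ is smooth and uniformly convex, the metric $D^2u/w$ associated with $L$ has a singularity of Grushin type at $\partial\Om$. Weyl laws for operators with a prescribed degeneracy along a smooth hypersurface are proved in \cite{VS,CPR,CDHT}. In our setting the degeneracy is produced by the nonlinear equation, and it need not have a normal form on any open piece of the boundary. From that literature and its predecessors we borrow the idea, going back to Seeley \cite{Seeley}, of applying the interior Weyl law at a scale that shrinks near the boundary. The way in which $\as(\Om)$ arises, as a dominated limit of local contributions, is modeled on the floating body theorem of Sch\"utt and Werner \cite{SW}.

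Some questions remain open. If $\as(\Om)=0$, as for polytopes, Theorem \ref{Main} does not identify the next term. The theorem exhibits the invariant of Theorem \ref{BNT} as a Weyl coefficient, but it does not settle the simplex conjecture for $n\ge3$. Also, \eqref{iteration} serves only as motivation, and we prove no convergence rate for the nonlinear iteration.

Section \ref{sec:prelim} collects the results we quote and proves two lemmas about $P$. Theorem \ref{Main} and Corollary \ref{hearing} are proved in Section \ref{sec:proof}.

\section{Background on the Monge-Amp\`ere Equation and Spectral Functions}\label{sec:prelim}

We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $\R^n_+=\{x_n>0\}$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

The first result combines Aleksandrov's estimate, Caffarelli's interior estimates and Schauder theory.

\begin{Theorem}[{Interior Estimates; \cite{Caffarelli} and \cite[Chapter 4]{Figalli}}]\label{interior}
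Let $S$ be a convex domain with $B_1(z_0)\subset S\subset B_n(z_0)$. Let $v\in C(\overline S)$ be convex, with $v=1$ on $\partial S$ and $\min v=v(0)=0$. Suppose that $\det D^2v=F(z,v)$ with $F$ smooth, and that $K^{-1}\le\det D^2v\le K$. Then $B_{2r}(0)\subset S$ for some $r=r(n,K)>0$. On $B_r(0)$, the matrix $(D^2v)^{-1}$ and all derivatives of $v$ are bounded in terms of $n$, $K$ and bounds for the derivatives of $F$ on $S\times[0,1]$.
\end{Theorem}

At the boundary the relevant model is
$$U(y):=\frac12|y'|^2+\frac{y_n^{n+2}}{(n+1)(n+2)},\qquad\det D^2U=y_n^n\quad\text{in }\R^n_+.$$

\begin{Theorem}[{Pointwise Boundary Estimate; \cite[Theorem 2.4 and Remark 2.5]{Savin}}]\label{savin}
Let $G\subset\R^n_+$ be a bounded convex domain with an interior tangent ball at $0\in\partial G$. Let $v\in C(\overline G)$ be convex, with $\det D^2v$ bounded, and assume the following.
\begin{itemize}
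\item[(a)] $v\ge0$, $v(0)=0$, and there is no $t>0$ such that $v\ge ty_n$ in $G$.
\item[(b)] $v>0$ on $\partial G\setminus\{0\}$, and $v=\frac12|y'|^2+o(|y'|^2)$ on $\partial G$ near $0$.
\item[(c)] For each $\eps>0$ there are $K>0$ and a neighborhood of $0$ in $G$ on which
$$(1-\eps)(y_n-K|y'|^2)_+^n\le\det D^2v\le(1+\eps)y_n^n.$$
\end{itemize}
Then there is $\tau\in\R^{n-1}$ such that $v(y'+\tau y_n,y_n)=(1+o(1))\,U(y)$ as $y\to0$ with $(y'+\tau y_n,y_n)\in\overline G$.
\end{Theorem}

The statement in \cite{Savin} is quantitative. For each small $\eta>0$ it provides a vector $\tau$ such that, near $0$, the function $v(y'+\tau y_n,y_n)$ lies between $U(y/(1+\eta))$ and $U(y/(1-\eta))$. The vector does not depend on $\eta$: if $\tau$ and $\tilde\tau$ both work, then $c|\tau-\tilde\tau|^2y_n^2\le v(\tau y_n,y_n)\le Cy_n^{n+2}$ for small $y_n$. This gives the form above.

Next, let $A$ be a non-negative self-adjoint operator in $L^2(G,m\,dz)$ which acts on $C_c^\infty(G)$ as an elliptic operator $-m^{-1}\partial_i(m\,a^{ij}\partial_j)$ with smooth coefficients. By elliptic regularity, the projector $\mathbf 1_{[0,\nu]}(A)$ has a smooth kernel $k(z,\tilde z)$ with respect to $m\,dz$. We call $e_A(z,\nu):=k(z,z)m(z)$ the \emph{spectral density} of $A$. If the spectrum is discrete, with eigenvalues $\nu_j$ and orthonormal eigenfunctions $\vp_j$, then $e_A(\cdot,\nu)=m\sum_{\nu_j\le\nu}\vp_j^2$.

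\begin{Theorem}[{Local Weyl Law; \cite{H68} and \cite[Sections 17.4 and 17.5]{H85}}]\label{localweyl}
If $B_r(0)\subset G$, then for all $\nu\ge0$,
$$\Big|e_A(0,\nu)-a_n\big(\det a^{ij}(0)\big)^{-\frac12}\nu^{\frac n2}\Big|\le K(1+\nu)^{\frac{n-1}2}.$$
The constant $K$ depends only on $n$, $r$, positive lower bounds for $m$ and $(a^{ij})$ in $B_r(0)$, and bounds for these functions and finitely many of their derivatives in $B_r(0)$.
\end{Theorem}

The dependence of $K$ is that given by the wave equation proof. For small $|t|$, finite propagation speed shows that the kernel of $\cos(t\sqrt A)$ near $0$ is determined by the coefficients in $B_r(0)$. Hadamard's parametrix computes this kernel with errors controlled by the listed quantities. The Tauberian step uses nothing else except that $e_A(0,\cdot)$ is non-decreasing.

From convex geometry we need the following facts. Let $H_\Om$ be the support function of $\Om$ and $S_\Om$ its surface area measure on $\Sp$.

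\begin{Lemma}[{Curvature Function and Affine Surface Area; \cite{Hug} and \cite[Chapters 2, 4 and 10]{Schneider}}]\label{convex}
The function $H_\Om$ is twice differentiable at almost every $\theta\in\Sp$. Let $\mathcal R(\theta)$ be its Hessian restricted to $\theta^\perp$, and let $f_\Om=\det\mathcal R$.
\begin{itemize}
\item[(i)] $f_\Om\,d\theta$ is the absolutely continuous part of $S_\Om$, and $\as(\Om)=\int_{\Sp}f_\Om^{n/(n+1)}d\theta$.
\item[(ii)] $S_\Om$ is weakly continuous with respect to Hausdorff convergence of $\overline\Om$.
\item[(iii)] $\as(\Om)^{n+1}\le n^{n+1}\omega_n^2|\Om|^{n-1}$, with equality only for ellipsoids.
\end{itemize}
\end{Lemma}

We turn to the eigenfunction. Both coefficients in Theorem \ref{Main} are invariant under dilations, so from now on we normalize
$$\lMA=1,\qquad\max_\Om w=1.$$
Then $\det D^2u=w^n$, and $|\Om|\le C$ by Theorem \ref{BNT}. We write
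$$dm=w^{n-1}dx,\qquad|\nabla\vp|_g^2=w\,u^{ij}\vp_i\vp_j,\qquad\E(\vp)=\int_\Om|\nabla\vp|_g^2\,dm,$$
so that $\E$ is the quadratic form of $L$. We also set
$$P:=\frac{u^{ij}w_iw_j}{w},\qquad Q:=1+P.$$

\begin{Lemma}[Hardy Inequality]\label{hardy}
For every $\vp$ in the form domain of $L$,
$$\int_\Om Q\vp^2\,dm\le4\,\E(\vp).$$
\end{Lemma}

\begin{proof}
The function $\psi=w^{1/2}$ satisfies $L\psi=(\frac n2+\frac P4)\psi$. For $\vp\in C_c^\infty(\Om)$, integration by parts gives
$$\E(\vp)-\int_\Om\frac{L\psi}{\psi}\vp^2\,dm=\int_\Om\psi^2|\nabla(\vp/\psi)|_g^2\,dm\ge0.$$
The general case follows by density and Fatou's lemma.
\end{proof}

For $0<t<1$, the set $\Om_t=\{w>t\}$ has smooth boundary with positive curvature. Let $x(\theta,t)$ be the point of $\partial\Om_t$ with outer normal $\theta$. At this point, let $\rho(\theta,t)=|\nabla w|$ and let $f(\theta,t)$ be the reciprocal of the Gauss curvature of $\partial\Om_t$. Thus $S_{\Om_t}=f(\theta,t)\,d\theta$.

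\begin{Lemma}\label{levelsets}
In the coordinates $(\theta,t)\in\Sp\times(0,1)$,
\begin{equation}\label{jacobian}
dx=\frac f\rho\,d\theta\,dt=\frac{\rho^n}{t^{n+1}P}\,d\theta\,dt.
\end{equation}
Moreover, $\rho(\theta,t)\ge(1-t)/\diam\Om$. As $t\downarrow0$, $\rho(\theta,t)$ increases to
$$\rho_0(\theta):=\sup_{x\in\Om}\frac{w(x)}{H_\Om(\theta)-x\cdot\theta},$$
and $\int_{\Sp}\rho_0^n\,d\theta\le C$. Finally, for all $s>0$,
\begin{equation}\label{distribution}
|\{w\le s\}|\le Cs,\qquad\int_{\{w>s\}}Q\,dx\le Cs^{-n},\qquad|\{Q>s\}|\le Cs^{-\alpha}.
\end{equation}
\end{Lemma}

\begin{proof}
The first equality in \eqref{jacobian} is the coarea formula. The second fundamental form of $\partial\Om_t$ is the restriction of $D^2u/\rho$ to $\theta^\perp$. Hence the cofactor matrix satisfies $\Phi^{ij}\theta_i\theta_j=\rho^{n-1}/f$. Since $\Phi^{ij}=t^nu^{ij}$ and $\nabla w=-\rho\theta$, we obtain $P=\rho^{n+1}/(t^{n+1}f)$, which is the second equality.

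The lower bound for $\rho$ follows from the concavity of $w$. Let $W(d)$ be the maximum of $w$ on the slice $\{H_\Om(\theta)-x\cdot\theta=d\}$. Then $W$ is concave and $W(0)=0$. On the slice through $x(\theta,t)$ we have $W=t$ and $W'=\rho(\theta,t)$. So $\rho(\theta,t)$ increases to $\sup_dW(d)/d=\rho_0(\theta)$ as $t\downarrow 0$. By the divergence theorem,
$$\int_{\Sp}\rho(\theta,t)^n\,d\theta=\int_{\partial\Om_t}\Phi^{ij}u_i\theta_j\,d\mathcal H^{n-1}=n\int_{\Om_t}\det D^2u\le n|\Om|,$$
and the bound for $\rho_0$ follows by monotone convergence.

The first two bounds in \eqref{distribution} are trivial for $s\ge1$, so let $s<1$. By concavity, $\Om_s$ contains a translate of $(1-s)\Om$, which gives the first bound. The second follows from \eqref{jacobian}, since
$$\int_{\{w>s\}}P\,dx\le C\int_s^1t^{-n-1}\,dt.$$
For the third, we have $|\{Q>s\}|\le C\sigma+Cs^{-1}\sigma^{-n}$ for every $\sigma>0$, and we choose $\sigma=s^{-\alpha}$.
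\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sec:proof}

We keep the normalization of Section \ref{sec:prelim}. For $\mu\ge1$ we write $e=e_L$ and
$$\delta:=\mu^{-\alpha},\qquad D_\mu(x):=\mu^{-\frac n2}e(x,\mu)-a_n.$$
The first step is to show that $Q$ controls the local behavior of $L$, with constants that do not depend on $\Om$.

\begin{Lemma}\label{charts}
At every point of $\Om$,
\begin{equation}\label{Qbounds}
Q\ge c\,w^{-\frac2n},\qquad|\nabla Q|_g^2\le CQ^3,
\end{equation}
and
\begin{equation}\label{Dbound}
|D_\mu|\le C\Big(\frac Q\mu\Big)^{\frac12}\Big(1+\frac Q\mu\Big)^{\frac{n-1}2}.
\end{equation}
\end{Lemma}

\begin{proof}
Fix $x_0\in\Om$. Let $w_0=w(x_0)$, let $\ell$ be the affine function tangent to $w$ at $x_0$, and consider the sections $S_t=\{x\in\Om:\ell-w<tw_0\}$. Define
$$h:=\sup\big\{t\in(0,\tfrac14]:\ |\ell-w_0|\le\tfrac12w_0\text{ on }S_t\big\}.$$
Since $w$ is strictly concave, $h>0$. On $S_h$ we have $\frac14w_0\le w\le\frac32w_0$, and therefore $S_h\Subset\Om$. If $h<\frac14$, then by compactness $\sup_{S_h}|\ell-w_0|=\frac12w_0$.

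By John's lemma there is a linear map $T$ such that $S=T^{-1}(S_h-x_0)$ lies between two concentric balls of radii $1$ and $n$. For $z\in S$ and $x=x_0+Tz$, put
$$v(z)=\frac{(\ell-w)(x)}{hw_0},\qquad\hat w(z)=\frac{w(x)}{w_0}=1+q\cdot z-hv(z),$$
where $q=T^t\nabla w(x_0)/w_0$. Then $v=1$ on $\partial S$, $\min v=v(0)=0$, and
$$\det D^2v=a\,\hat w^n,\qquad a:=h^{-n}(\det T)^2,\qquad\tfrac14\le\hat w\le\tfrac32.$$
Comparison with paraboloids on the two balls gives $c\le a\le C$. Since $|q\cdot z|\le\frac12$ on $S$, which contains a unit ball, we have $|q|\le C$. If $h<\frac14$, then also $|q|\ge\frac1{4n}$, because $S\subset B_{2n}(0)$.

By Theorem \ref{interior}, there is a ball $B_c(0)$ on which $D^2v\ge cI$ and all derivatives of $v$ and $\hat w$ have bounds independent of $x_0$ and $\Om$. In the variable $z$,
$$hL=-\hat w\,v^{ij}\partial_{ij},\qquad hQ=h+\frac{v^{ij}\hat w_i\hat w_j}{\hat w}.$$
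We have $\nabla\hat w(0)=q$, and either $h=\frac14$ or $|q|\ge c$. In both cases,
\begin{equation}\label{hQ}
c\le hQ(x_0)\le C.
\end{equation}
The $z$-gradient of $hQ$ is bounded, so $|\nabla Q|_g^2\le Ch^{-3}$ at $x_0$. Also $S_h\subset\{w\le\frac32w_0\}$, so \eqref{distribution} gives $ch^{n/2}\le|S_h|\le Cw_0$. Together with \eqref{hQ}, these estimates prove \eqref{Qbounds}.

Finally, apply Theorem \ref{localweyl} to $hL$ in the variable $z$, with $\nu=h\mu$. The coefficient matrix has determinant $1/a$, and $dx=a^{1/2}h^{n/2}dz$. Hence
$$a^{\frac12}h^{\frac n2}\big|e(x_0,\mu)-a_n\mu^{\frac n2}\big|\le C(1+h\mu)^{\frac{n-1}2}.$$
In view of \eqref{hQ}, this is \eqref{Dbound}.
\end{proof}

By \eqref{Qbounds}, $Q\to\infty$ at $\partial\Om$. Lemma \ref{hardy} and Rellich's theorem then show that the form domain of $L$ embeds compactly in $L^2(dm)$. So the spectrum is discrete, and since $\mu^\gamma=\mu^{n/2}\delta$,
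\begin{equation}\label{remainder}
\mu^{-\gamma}\big(N(\mu)-a_n|\Om|\mu^{\frac n2}\big)=\frac1\delta\int_\Om D_\mu\,dx.
\end{equation}
We now show that most of this integral comes from the layer
$$E_\mu=E_\mu(M,\eps):=\big\{M^{-1}\le Q/\mu\le M,\ \ \eps\le w/\delta\le\eps^{-1}\big\}.$$

\begin{Proposition}\label{tails}
For all $\mu\ge1$, $M\ge16$ and $0<\eps<1$,
\begin{equation}\label{uniform}
\frac1\delta\int_\Om|D_\mu|\,dx\le C
\end{equation}
and
\begin{equation}\label{outside}
\frac1\delta\int_{\Om\setminus E_\mu}|D_\mu|\,dx\le C\big(M^{-\frac16}+M^{-\alpha}\big)+C_M\,\eps,
\end{equation}
where $C_M$ depends only on $n$ and $M$.
\end{Proposition}

\begin{proof}
Since $n\ge2$, we have $\frac12-\alpha\ge\frac16$. By \eqref{Dbound} and \eqref{distribution},
\begin{equation}\label{low}
\int_{\{Q<\mu/M\}}|D_\mu|\,dx\le C\mu^{-\frac12}\int_0^{\mu/M}s^{-\frac12}|\{Q>s\}|\,ds\le CM^{-\frac16}\delta.
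\end{equation}

Where $Q$ is much larger than $\mu$, the bound \eqref{Dbound} is too weak, and we use the Hardy inequality instead. Let $\chi=\eta(Q/\mu)$, where $\eta$ is a fixed smooth function with $\eta=0$ on $(-\infty,8]$ and $\eta=1$ on $[16,\infty)$. By \eqref{Qbounds}, $1-\chi$ has compact support in $\Om$ and $|\nabla\chi|_g^2\le C\mu$.

Let $\vp_j$ be an eigenfunction with eigenvalue $\mu_j\le\mu$. Then $\chi\vp_j$ and $\chi^2\vp_j$ belong to the form domain. Testing the equation with $\chi^2\vp_j$ and using Lemma \ref{hardy}, we get
$$\frac14\int_\Om Q\chi^2\vp_j^2\,dm\le\E(\chi\vp_j)=\mu_j\int_\Om\chi^2\vp_j^2\,dm+\int_\Om|\nabla\chi|_g^2\,\vp_j^2\,dm.$$
On the support of $\chi$ we have $\mu_j\le Q/8$, so the first term on the right can be absorbed on the left. Summing over an orthonormal family of such eigenfunctions and using \eqref{Dbound} and \eqref{distribution}, we find
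$$\int_{\{Q\ge16\mu\}}Q\,e(x,\mu)\,dx\le C\mu\int_{\{8\mu\le Q\le16\mu\}}e(x,\mu)\,dx\le C\mu^{1+\frac n2}\delta.$$
It follows that
\begin{equation}\label{high}
\int_{\{Q>M\mu\}}|D_\mu|\,dx\le CM^{-1}\delta+a_n|\{Q>M\mu\}|\le CM^{-\alpha}\delta.
\end{equation}

On the remaining set $\{\mu/M\le Q\le M\mu\}$ we have $|D_\mu|\le C_M$, and this set has measure at most $CM^\alpha\delta$. Taking $M=16$ gives \eqref{uniform}. By \eqref{distribution}, the part of this set where $w<\eps\delta$ has measure at most $C\eps\delta$. The part where $w>\delta/\eps$ has measure at most
$$\frac M\mu\int_{\{w>\delta/\eps\}}Q\,dx\le CM\eps^n\delta.$$
Combined with \eqref{low} and \eqref{high}, this gives \eqref{outside}.
\end{proof}

It remains to analyze the layer. We call $\theta\in\Sp$ \emph{regular} if $H_\Om$ is twice differentiable at $\theta$, $f_\Om(\theta)>0$ and $\rho_0(\theta)<\infty$. By Lemmas \ref{convex} and \ref{levelsets}, almost every $\theta$ with $f_\Om(\theta)>0$ is regular. For regular $\theta$ we put
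$$\beta=\beta(\theta):=\rho_0(\theta)f_\Om(\theta)^{-\alpha}.$$

\begin{Lemma}\label{expansion}
Let $\theta$ be regular. There is a volume-preserving affine map $\Lambda$ with the following properties.
\begin{itemize}
\item[(i)] $H_\Om(\theta)-\Lambda y\cdot\theta$ is a positive multiple of $y_n$, and $G=\Lambda^{-1}\Om\subset\R^n_+$ has an interior tangent ball at $0\in\partial G$.
\item[(ii)] $w(\Lambda y)=\beta\,(y_n-v(y))$, where $v(y)=(1+o(1))\,U(y)$ as $y\to0$ in $G$.
\end{itemize}
\end{Lemma}

\begin{proof}
After a rigid motion we may assume that $\theta=-e_n$ and $\nabla H_\Om(\theta)=0$. The lower boundary of $\Om$ is the graph of a convex function, whose Legendre transform is
$$H_\Om(p',-1)=\tfrac12\,p'\cdot\mathcal Rp'+o(|p'|^2),\qquad\mathcal R=\mathcal R(\theta)>0.$$
Therefore $\overline\Om$ meets $\{x_n=0\}$ only at $0$, and near $0$ the boundary is given by $x_n=\frac12x'\cdot\mathcal R^{-1}x'+o(|x'|^2)$.

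With $f_0=f_\Om(\theta)$, change variables by
$$x'=(f_0^{-\alpha}\mathcal R)^{\frac12}y',\qquad x_n=f_0^{-\alpha}y_n.$$
This map preserves volume. The new domain $G$ has boundary $y_n=\frac12|y'|^2+o(|y'|^2)$ near $0$. The function $W(y)=w(x)/\beta$ satisfies $\det(-D^2W)=W^n$ and $\sup_GW/y_n=1$. Consequently, $v=y_n-W$ satisfies hypotheses (a) and (b) of Theorem \ref{savin}, and $\det D^2v=W^n\le y_n^n$.

We check the lower bound in (c). Choose $K$ so that, near $0$, $\overline G$ contains the set $\{y_n\ge K|y'|^2\}$. Given $\eps\in(0,\frac14)$, fix $p\in G$ with $W(p)\ge(1-\eps)p_n$. For $y$ close to $0$ with $y_n>4K|y'|^2$, let
$$s=(1-\eps)\,\frac{y_n-4K|y'|^2}{p_n}.$$
Then $y_n-sp_n\ge\eps y_n+3K|y'|^2$ and $s\le y_n/p_n$. If $y$ is close enough to $0$, it follows that
$$(1-s)(y_n-sp_n)\ge\tfrac23\eps y_n+2K|y'|^2\ge K|y'-sp'|^2.$$
Thus $(y-sp)/(1-s)\in\overline G$, and by concavity
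$$W(y)\ge sW(p)\ge(1-\eps)^2(y_n-4K|y'|^2).$$
Since $\eps$ is arbitrary, (c) holds. We apply Theorem \ref{savin} and compose our change of variables with the volume-preserving map $y\mapsto(y'+\tau y_n,y_n)$ to obtain $\Lambda$.
\end{proof}

The operator associated with the model $U$ is
$$L_\infty:=-z_n\big(\Delta_{z'}+z_n^{-n}\partial_{z_n}^2\big)\qquad\text{in }L^2(\R^n_+,z_n^{n-1}dz).$$
We take the Friedrichs extension from $C_c^\infty(\R^n_+)$, whose form is
$$\E_\infty(\vp)=\int_{\R^n_+}\big(z_n^n|\nabla_{z'}\vp|^2+\vp_{z_n}^2\big)\,dz.$$
The dilations $\Delta_t z:=(t^{\frac{n+2}2}z',tz_n)$ show that $L_\infty$ is unitarily equivalent to each of its positive multiples. Since the Hilbert space is separable, $L_\infty$ has no positive eigenvalue. Invariance under these dilations and under translations in $z'$ also shows that
\begin{equation}\label{scaling}
e_{L_\infty}(z,\nu)=\nu^{\frac n2}e_\infty(\nu^\alpha z_n)
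\end{equation}
for a continuous function $e_\infty$ on $(0,\infty)$.

\begin{Lemma}\label{blowup}
Let $\theta$ be regular and $s>0$. At the point $x(\theta,\delta s)$ we have, as $\mu\to\infty$,
$$\frac P\mu\to\Big(\frac\beta s\Big)^{n+1},\qquad D_\mu\to e_\infty\Big(\frac s\beta\Big)-a_n.$$
\end{Lemma}

\begin{proof}
With the notation of Lemma \ref{expansion}, substitute $x=\Lambda\Delta_\delta z$. Then $dx=\mu^{-n/2}dz$. The domains $G_\mu=\Delta_\delta^{-1}G$ lie in $\R^n_+$ and eventually contain any given compact subset of $\R^n_+$. Define
$$v_\mu(z)=\delta^{-n-2}v(\Delta_\delta z),\qquad w_\mu(z)=\frac{w(x)}{\beta\delta}=z_n-\frac{v_\mu(z)}\mu.$$
Then $\det D^2v_\mu=w_\mu^n$, and $v_\mu\to U$ locally uniformly in $\R^n_+$. Since $U$ is strictly convex, Theorem \ref{interior} applies to small sections of $v_\mu$. Hence $v_\mu\to U$ and $w_\mu\to z_n$ in $C^\infty_{loc}(\R^n_+)$.

In the variable $z$, the operator $L/\mu$ becomes the Friedrichs extension $L_\mu$ of $-w_\mu v_\mu^{ij}\partial_{ij}$ in $L^2(G_\mu,m_\mu\,dz)$, where $m_\mu=w_\mu^{n-1}$. We denote its form by $\E_\mu$. Furthermore,
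$$\mu^{-\frac n2}e(x,\mu)=e_{L_\mu}(z,1),\qquad\frac P\mu=P_\mu:=\frac{v_\mu^{ij}\,\partial_iw_\mu\,\partial_jw_\mu}{w_\mu}\to z_n^{-n-1}\quad\text{in }C^\infty_{loc}.$$

The maps $z\mapsto(\nabla_{z'}v_\mu,w_\mu)$ converge to the identity in $C^1_{loc}$. So for large $\mu$ they take the value $(0,s/\beta)$ at points $z_\mu\to(0,s/\beta)$. At $z_\mu$ the gradient of $w_\mu$ is a positive multiple of $e_n$, and therefore $\Lambda\Delta_\delta z_\mu=x(\theta,\delta s)$. This proves the first limit. The second will follow once we show that
\begin{equation}\label{densityconv}
e_{L_\mu}(z,1)\to e_\infty(z_n)\quad\text{locally uniformly in }\R^n_+.
\end{equation}

Fix a real $\psi\in C_c^\infty(\R^n_+)$ and $\zeta>0$, and let $\vp_\mu=(L_\mu+\zeta)^{-1}(\psi/m_\mu)$. Testing the equation with $\vp_\mu$ and applying Lemma \ref{hardy} shows that
$$\E_\mu(\vp_\mu)+\int_{G_\mu}(1+P_\mu)\,\vp_\mu^2\,m_\mu\,dz$$
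remains bounded. Along a subsequence, $\vp_\mu$ converges weakly in $H^1_{loc}(\R^n_+)$ to a function $\vp$. This function solves $(L_\infty+\zeta)\vp=\psi/z_n^{n-1}$ in the sense of distributions, and by lower semicontinuity
$$\E_\infty(\vp)+\int_{\R^n_+}\big(z_n^{n-1}+z_n^{-2}\big)\vp^2\,dz<\infty.$$

The weight $z_n^{-2}$ forces the correct boundary condition. Indeed, take cutoffs $\chi_k(z_n)$ that equal $1$ on $[2/k,k]$, vanish outside $[1/k,2k]$, and satisfy $|\chi_k'|\le C/z_n$. Then $\chi_k\vp\to\vp$ in the form norm, and each $\chi_k\vp$ can be cut off in $z'$ and mollified. Thus $\vp$ lies in the form domain of $L_\infty$, and $\vp=(L_\infty+\zeta)^{-1}(\psi/z_n^{n-1})$. In particular, $\int\psi\vp_\mu\,dz\to\int\psi\vp\,dz$ as $\mu\to\infty$, without passing to a subsequence.

As functions of $\zeta$, these integrals are the Stieltjes transforms of the spectral measures of $\psi/m_\mu$ for $L_\mu$ and of $\psi/z_n^{n-1}$ for $L_\infty$. The total masses also converge, so the measures converge weakly. The limit has no atom at $1$, so the masses of $[0,1]$ converge. If $k_\mu$ and $k_\infty$ are the kernels of $\mathbf 1_{[0,1]}(L_\mu)$ and $\mathbf 1_{[0,1]}(L_\infty)$, this says that
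$$\iint k_\mu(z,\tilde z)\psi(z)\psi(\tilde z)\,dz\,d\tilde z\to\iint k_\infty(z,\tilde z)\psi(z)\psi(\tilde z)\,dz\,d\tilde z.$$
Since $\|L_\mu^j\mathbf 1_{[0,1]}(L_\mu)\|\le1$ for every $j$, interior elliptic estimates bound the symmetric kernels $k_\mu$ in $C^\infty_{loc}(\R^n_+\times\R^n_+)$. By polarization, their only possible limit is $k_\infty$. This proves \eqref{densityconv}.
\end{proof}

We can now integrate over the layer. For regular $\theta$, let
$$I(\theta):=[M^{-\alpha},M^\alpha]\cap\Big[\frac\eps{\beta(\theta)},\frac1{\eps\beta(\theta)}\Big].$$

\begin{Proposition}\label{layer}
For fixed $M$ and $\eps$,
$$\lim_{\mu\to\infty}\frac1\delta\int_{E_\mu}D_\mu\,dx=\int_{\{f_\Om>0\}}f_\Om(\theta)^{\frac n{n+1}}\int_{I(\theta)}\big(e_\infty(\sigma)-a_n\big)\,d\sigma\,d\theta.$$
The same formula holds with $|D_\mu|$ and $|e_\infty-a_n|$ in place of $D_\mu$ and $e_\infty-a_n$.
\end{Proposition}

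\begin{proof}
We give the proof for $D_\mu$; the one for $|D_\mu|$ is identical. For large $\mu$, formula \eqref{jacobian} with $t=\delta s$ gives
\begin{equation}\label{layerintegral}
\frac1\delta\int_{E_\mu}D_\mu\,dx=\int_{\Sp}\int_\eps^{1/\eps}\mathbf 1_{\{M^{-1}\le Q/\mu\le M\}}\,D_\mu\,\frac f\rho\,ds\,d\theta,\qquad\frac f\rho=\frac{\rho^n}{s^{n+1}}\,\frac\mu P,
\end{equation}
where all functions are evaluated at $x(\theta,\delta s)$. On $E_\mu$ we have $|D_\mu|\le C_M$ and, once $\mu\ge2M$, also $P\ge\mu/(2M)$. So the integrand is dominated by $C_M\eps^{-n-1}\rho_0^n$, which is integrable by Lemma \ref{levelsets}.

Let $\theta$ be regular. Lemma \ref{blowup} gives
$$\frac f\rho\to\frac{\rho_0^n}{\beta^{n+1}}=\frac{f_\Om^{n/(n+1)}}\beta.$$
It also gives the limits of $D_\mu$ and of the indicator function, the latter for all but two values of $s$. By dominated convergence and the substitution $s=\beta\sigma$, the part of \eqref{layerintegral} over $\{f_\Om>0\}$ converges to the asserted limit.

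It remains to show that $Z=\{f_\Om=0\}$ contributes nothing. The singular part of $S_\Om$ is carried by a Lebesgue null set. So for any $\eta>0$ there is a compact set $Z'\subset Z$ with
$$S_\Om(Z')=0,\qquad\int_{Z\setminus Z'}\rho_0^n\,d\theta<\eta.$$
The contribution of $Z\setminus Z'$ to \eqref{layerintegral} is at most $C_M\eps^{-n-2}\eta$ in absolute value. As $t\to0$, the sets $\overline{\Om_t}$ converge to $\overline\Om$. Since $Z'$ is closed, Lemma \ref{convex}(ii) yields
$$\limsup_{t\to0}\int_{Z'}f(\theta,t)\,d\theta\le S_\Om(Z')=0.$$
Because $1/\rho\le2\diam\Om$ for $t\le\frac12$, the contribution of $Z'$ tends to $0$. Letting $\eta\to0$ completes the proof.
\end{proof}

Apply Proposition \ref{layer} to $|D_\mu|$ when $\Om$ is a ball, and let $\eps\to0$ and then $M\to\infty$. By \eqref{uniform} and monotone convergence, $e_\infty-a_n\in L^1(0,\infty)$. We may therefore define
\begin{equation}\label{bn}
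b_n:=\int_0^\infty\big(a_n-e_\infty(\sigma)\big)\,d\sigma.
\end{equation}
The last ingredient is the sign of this constant. We use a localized version of Symanzik's path integral argument \cite{Symanzik}.

\begin{Lemma}\label{positivity}
$b_n>0$.
\end{Lemma}

\begin{proof}
Let $k(z_n)$ be the density, with respect to $dz$, of the kernel of $e^{-L_\infty}$ on the diagonal. By \eqref{scaling},
$$k(\sigma)=\int_0^\infty e^{-\nu}\nu^{\frac n2}e_\infty(\nu^\alpha\sigma)\,d\nu.$$
Since $a_n\Gamma(\frac n2+1)=(4\pi)^{-n/2}$, Fubini's theorem gives
\begin{equation}\label{heat}
\int_0^\infty\big((4\pi)^{-\frac n2}-k(\sigma)\big)\,d\sigma=\Gamma(\gamma+1)\,b_n.
\end{equation}

The Fourier transform in $z'$ decomposes $L_\infty$ into the operators $T+|\xi|^2\sigma$, $\xi\in\R^{n-1}$, where $T=-\sigma^{1-n}\partial_\sigma^2$ with the Dirichlet condition at $0$. In the variable $r=2\alpha\,\sigma^{(n+1)/2}$,
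$$-T=\partial_r^2+\frac{1-2\alpha}r\,\partial_r.$$
Up to a linear change of time, this generates the Bessel process of index $-\alpha$ killed at $0$. The diagonal density $p(\sigma)$ of $e^{-T}$ is therefore given by \cite[Appendix 1]{BS}
\begin{equation}\label{bessel}
p(\sigma)\,d\sigma=\frac r2\,e^{-r^2/2}I_\alpha(r^2/2)\,dr,
\end{equation}
where $I_\alpha$ is the modified Bessel function.

Let $\mathbb P_\sigma$ be the law of the bridge $(X_t)_{0\le t\le1}$ from $\sigma$ to $\sigma$ for the killed diffusion generated by $-T$. By the Chapman-Kolmogorov equations, the loop measure $\mathbb B=\int_0^\infty p(\sigma)\,\mathbb P_\sigma\,d\sigma$ is invariant under rotations of the time circle $\R/\mathbb Z$. Put $J(\sigma)=(4\pi\sigma)^{-(n-1)/2}$. The Feynman-Kac formula, followed by a Gaussian integration in $\xi$, gives
$$k(\sigma)=p(\sigma)\int J\Big(\int_0^1X_t\,dt\Big)\,d\mathbb P_\sigma.$$

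Let $F=\mathbf 1_{(0,S)}$ with $S>0$. The function $J$ is convex, and both $F$ and $J$ are non-increasing. Using rotation invariance, Jensen's inequality and Chebyshev's integral inequality in turn, we obtain
\begin{align*}
\int_0^Sk\,d\sigma&=\int\Big(\int_0^1F(X_t)\,dt\Big)J\Big(\int_0^1X_t\,dt\Big)\,d\mathbb B\\
&\le\int\Big(\int_0^1F(X_t)\,dt\Big)\Big(\int_0^1J(X_t)\,dt\Big)\,d\mathbb B\\
&\le\int\int_0^1F(X_t)J(X_t)\,dt\,d\mathbb B=\int_0^SJp\,d\sigma.
\end{align*}
Since $(4\pi)^{-n/2}d\sigma=(4\pi)^{-1/2}J\,dr$, it follows from \eqref{bessel} that
\begin{equation}\label{Psi}
\int_0^S\big((4\pi)^{-\frac n2}-k\big)\,d\sigma\ge\int_0^SJ\,d\Psi,\qquad\Psi(\sigma):=\frac r{2\sqrt\pi}-\frac12\int_0^{r^2/2}e^{-y}I_\alpha(y)\,dy.
\end{equation}

We claim that $\Psi>0$. Recall that $I_\alpha(y)\le I_0(y)=\frac1\pi\int_0^\pi e^{y\cos\phi}\,d\phi$. With $\tau=\tan(\phi/2)$,
$$\int_0^{r^2/2}e^{-y}I_0(y)\,dy=\frac1\pi\int_0^\infty\frac{1-e^{-r^2\tau^2/(1+\tau^2)}}{\tau^2}\,d\tau<\frac1\pi\int_0^\infty\frac{1-e^{-r^2\tau^2}}{\tau^2}\,d\tau=\frac r{\sqrt\pi},$$
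which proves the claim. As $\sigma\to0$ we have $J\Psi=O(\sigma)$. So we may integrate by parts in \eqref{Psi} and let $S\to\infty$. By \eqref{heat},
$$\Gamma(\gamma+1)\,b_n\ge\int_0^\infty|J'|\,\Psi\,d\sigma>0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
As explained in Section \ref{sec:prelim}, we may assume $\lMA=1$. Discreteness of the spectrum was shown after Lemma \ref{charts}. The estimate in (i) follows from \eqref{remainder} and \eqref{uniform}.

For (ii), fix $M\ge16$ and let $\eps\to0$ in the limit given by Proposition \ref{layer}. For each regular $\theta$, the interval $I(\theta)$ eventually equals $[M^{-\alpha},M^\alpha]$. By dominated convergence and Lemma \ref{convex}(i), the limit tends to
$$\as(\Om)\int_{M^{-\alpha}}^{M^\alpha}\big(e_\infty(\sigma)-a_n\big)\,d\sigma.$$
Combining this with \eqref{outside}, we get
$$\limsup_{\mu\to\infty}\bigg|\frac1\delta\int_\Om D_\mu\,dx-\as(\Om)\int_{M^{-\alpha}}^{M^\alpha}(e_\infty-a_n)\,d\sigma\bigg|\le C\big(M^{-\frac16}+M^{-\alpha}\big).$$
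Now let $M\to\infty$. By \eqref{remainder} and \eqref{bn},
$$\lim_{\mu\to\infty}\mu^{-\gamma}\big(N(\mu)-a_n|\Om|\mu^{\frac n2}\big)=-b_n\as(\Om),$$
and $b_n>0$ by Lemma \ref{positivity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hearing}]
Since $a_n$ and $b_n$ are non-zero, the function $N$ determines
$$\mathcal V=\lMA^{\frac12}|\Om|\qquad\text{and}\qquad\mathcal S=\lMA^{\frac{n-1}{2(n+1)}}\as(\Om).$$
Hence it determines $\mathcal V^2=\lMA|\Om|^2$ and $\mathcal S^{n+1}/\mathcal V^{n-1}=\as(\Om)^{n+1}/|\Om|^{n-1}$. If $\Om$ has the spectrum of a ball, then equality holds in Lemma \ref{convex}(iii), and so $\Om$ is an ellipsoid.
\end{proof}

\end{document}
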